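\documentclass[10pt]{amsart}
\usepackage[margin=1.13in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\supp}{supp}

\title[Failure of conditional regularisation]{Failure of conditional
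regularisation for weak solutions of the Landau and Boltzmann equations
with very soft potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the spatially inhomogeneous Landau and Boltzmann equations
on $\T^3$ with $\gamma<-2$. This includes the Landau--Coulomb equation.
From every smooth, positive, rapidly decaying initial datum we construct
infinitely many weak solutions whose mass, energy and entropy densities
are \emph{continuous and bounded}, without vacuum, and which are
\emph{unbounded on every open set at every positive time}. They satisfy
the local conservation laws and, for data away from local equilibrium,
the local entropy inequality. The conditional regularisation conjecture
of Imbert, Mouhot and Silvestre is therefore false for weak solutions,
for physical kernels in dimension three. For the Landau equation the
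threshold is sharp: when $-2\le\gamma\le0$, every weak solution in the
same class is locally bounded.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Boltzmann and Landau equations}

Fix $0<T<\infty$ and let $\Omega=[0,T]\times\T^3$, with
$\T^3=\R^3/\Z^3$. We study non-negative solutions of
\begin{equation}\label{eq:main}
 \cT f:=\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad
 (t,x)\in\Omega,\quad v\in\R^3 .
\end{equation}
Write $z=v-v_*$ and $\hat z=z/|z|$. The \emph{Boltzmann operator} is
\[
 Q(f,f)=\int_{\R^3}\int_{\mathbb S^2}(f'f'_*-ff_*)\,|z|^\gamma
 b(\cos\theta)\dd\sigma\dd v_*,\qquad
 v',v'_*=\frac{v+v_*}2\pm\frac{|z|}2\sigma ,
\]
where $\cos\theta=\hat z\cdot\sigma$ and $\gamma>-3$. We only ask that
$b\ge0$ and that, for some $\beta\in(0,1)$,
\begin{equation}\label{eq:b}
 0<\int_{\mathbb S^2}b(\cos\theta)(\sin\theta)^{1+\beta}\dd\sigma<\infty .
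\end{equation}
This allows the non-cutoff kernels $b\approx\theta^{-2-2s}$,
$s\in(0,1)$, of \cite{IMS}. A repulsive force $r^{-\alpha}$ gives
$\gamma=\frac{\alpha-5}{\alpha-1}$ and $s=\frac1{\alpha-1}$.
The \emph{Landau operator}, which plays the role of $s=1$, is
\[
 Q(f,f)=\nabla\cdot\int_{\R^3}|z|^{\gamma+2}\,\Pi(z)
 \big(f_*\nabla f-f(\nabla f)_*\big)\dd v_*,\qquad
 \Pi(z)=\Id-\hat z\otimes\hat z ,
\]
with $\gamma\ge-3$. The Coulomb interaction is $\gamma=-3$. Potentials
are called \emph{very soft} when $\gamma+2s<0$. For the Landau equation
this means $\gamma<-2$.

Both operators have the weak form
$\int Q(f,f)\varphi\dd v=\frac12\iint ff_*\,\cK\varphi\dd v\dd v_*$,
where respectively
\begin{align*}
 \cK\varphi&=|z|^\gamma\int_{\mathbb S^2}b(\cos\theta)
 \big(\varphi'+\varphi'_*-\varphi-\varphi_*\big)\dd\sigma,\\
 \cK\varphi&=|z|^{\gamma+2}\,\Pi(z):\big(D^2\varphi+(D^2\varphi)_*\big)
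 -4|z|^\gamma z\cdot\big(\nabla\varphi-(\nabla\varphi)_*\big).
\end{align*}
In the first line the azimuthal integration is done first. In both cases
$|\cK\varphi|\le C|z|^{\gamma+2}\|D^2\varphi\|_\infty$.

\subsection{The question at hand}

The mass, energy and entropy densities are
\[
 M=\int f\dd v,\qquad E=\int|v|^2f\dd v,\qquad H=\int f\ln f\dd v .
\]
We say that $f$ satisfies the \emph{hydrodynamic bounds} if, on $\Omega$,
\begin{equation}\label{eq:hydro}
 0<m_0\le M\le M_0,\qquad E\le E_0,\qquad H\le H_0 .
\end{equation}
Imbert, Mouhot and Silvestre \cite{IMS} formulated the following
conjecture for the Boltzmann equation without cutoff, and discussed it
for the Landau equation as well.

\medskip
\noindent\textbf{Conjecture (conditional regularisation).}
\emph{Every solution in $L^\infty_tL^1_{x,v}$ that satisfies
\eqref{eq:hydro} is bounded and smooth for $t>0$.}
\medskip

They also proposed a weaker form, with smooth and decaying initial data,
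and they singled out very soft potentials and the Landau--Coulomb
equation as open. The conjecture does not specify a notion of solution.
We study it for solutions in the sense of distributions, and ask whether
the restriction to moderately soft potentials in the known results is a
property of the equation or only of the proofs.

\subsection{Known results of conditional regularisation}

\subsubsection{The range $\gamma+2s\ge0$}
For the Boltzmann equation with $0\le\gamma+2s\le2$, the $L^\infty$
bound of Silvestre \cite{Sil} and the decay estimates of \cite{IMS} led
to the proof by Imbert and Silvestre \cite{IS} of a priori $C^\infty$
estimates for classical solutions. Ouyang and Silvestre \cite{OS} proved
the $L^\infty$ bound for weak solutions that have some Sobolev regularity
in $v$. For the Landau equation, see \cite{CSS,GIMV,HS}. For soft
potentials, slowly decaying data can limit the gain of derivatives
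\cite{HJ}.

\subsubsection{Very soft potentials}
Here the known criteria need more than \eqref{eq:hydro}. They assume for
instance a bound in $L^\infty_{t,x}L^p_v$ with $p>3/(3+\gamma+2s)$
\cite{HST}, or a weighted supremum norm that is integrable in time
\cite{GHS}. In the spatially homogeneous case, smooth solutions exist
globally for the physical kernels \cite{GS,ISV}. The implosions of
\cite{BCG} concern very hard potentials and violate \eqref{eq:hydro}.

\subsection{Main results}

Set
\[
 I(f,g)=\iint|f(v)||g(v_*)|\,|z|^{\gamma+2}\dd v\dd v_*,\qquad
 \cI(f)=\int_\Omega I(f,f)\dd t\dd x .
\]
The next definition is the usual one for soft potentials
\cite{Vil,Des}, with the transport term added.

\begin{defn}[Weak solutions]\label{d:weak}
A non-negative $f\in C([0,T];L^1(\T^3\times\R^3))$ is a \emph{weak
solution} of \eqref{eq:main} if $\cI(f)<\infty$ and, for all
$\varphi\in C^2_c(\Omega\times\R^3)$ and $t\in[0,T]$,
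\begin{equation}\label{eq:weak}
 \Big[\iint f\varphi\dd x\dd v\Big]_0^t
 =\int_0^t\!\!\iint f\,\cT\varphi
 +\frac12\int_0^t\!\!\iiint ff_*\,\cK\varphi .
\end{equation}
\end{defn}

For $p>1$ we work in the class
\[
 \cX_p=C\big(\Omega;L^p_8(\R^3)\big),\qquad
 \|g\|_{L^p_k}=\|\jp v^kg\|_{L^p(\R^3)} .
\]
If $0\le f\in\cX_p$, then $M$, $E$, $H$ and their fluxes are continuous
on $\Omega$ (see \eqref{eq:entcont}). Thus \eqref{eq:hydro} holds as soon
as $M>0$. A weak solution in $\cX_p$ satisfies the local conservation
laws of mass, momentum and energy: test \eqref{eq:weak} with truncations
of $1,v,|v|^2$. We also define the distribution
\[
 \Xi[f]=\partial_tH+\nabla_x\cdot\int vf\ln f\dd v .
\]
The \emph{local entropy inequality} is $\Xi[f]\le0$.

\begin{thm}[Failure of conditional regularisation]\label{thm:fail}
Let $Q$ be the Landau operator with $-3\le\gamma<-2$, or the Boltzmann
operator with $-3<\gamma<-2$. There is $p=p(\gamma)>1$ with the following
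property. For every smooth, positive, rapidly decaying $f_0$ on
$\T^3\times\R^3$, there are infinitely many weak solutions $f\in\cX_p$
with $f(0)=f_0$ such that:
\begin{enumerate}
\item the hydrodynamic bounds \eqref{eq:hydro} hold;
\item $f(t)\notin L^2(U)$ for every $t\in(0,T]$ and every non-empty open
set $U\subset\T^3\times\R^3$.
\end{enumerate}
Suppose in addition that $v\mapsto f_0(x-tv,v)$ is a Maxwellian for no
$(t,x)\in\Omega$, as is the case for any non-Maxwellian $f_0=f_0(v)$.
Then these solutions can be chosen so that
\begin{enumerate}
\item[(3)] $\Xi[f]$ is a continuous, strictly negative function.
\end{enumerate}
\end{thm}

This follows from a stronger statement: the local conservation laws are
the only obstruction to approximation by weak solutions, even uniformly
in $(t,x)$.

\begin{thm}[Flexibility]\label{thm:flex}
Let $Q$ and $p$ be as in Theorem~\ref{thm:fail}. Let $\bar f$ be smooth
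and positive on $\Omega\times\R^3$, with $\bar f$ and $\cT\bar f$ rapidly
decaying, and assume that
\[
 \int\cT\bar f\;(1,v,|v|^2)\dd v=0\quad\text{on }\Omega .
\]
For every $\eps\in(0,\frac12)$ there is a weak solution $f\in\cX_p$ with
$f(0)=\bar f(0)$, which has property \textup{(2)} above and satisfies
\[
 f\ge(1-\eps)\bar f,\qquad
 \sup_\Omega\big\|e^{|v|^2}(f-\bar f)\big\|_{L^p_v}\le\eps,\qquad
 \big\|\Xi[f]-\Xi[\bar f]\big\|_{C(\Omega)}\le\eps .
\]
\end{thm}

For the Landau equation, the restriction on $\gamma$ is exactly the right
one.

\begin{thm}[Rigidity]\label{thm:rigid}
Let $Q$ be the Landau operator with $-2\le\gamma\le0$, and let $p>1$.
Every weak solution $f\in\cX_p$ with $M>0$ is locally bounded in
$(0,T)\times\T^3\times\R^3$.
\end{thm}

\begin{remarks}
\begin{enumerate}
\item Theorem~\ref{thm:fail} disproves both forms of the conjecture for
weak solutions. It covers the inverse power laws with $2<\alpha<7/3$ and
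the whole very soft range of the Landau equation. In (1) and (2) the
datum may be a global Maxwellian. By Theorem~\ref{thm:flex}, the fields
$M$, $E$, $H$ can then be kept uniformly as close to constants as we
wish, and $f$ has a Gaussian moment bounded on $\Omega$.
\item The theorem is also an existence result. It gives distributional
solutions with all five local conservation laws, for large data and on
any bounded time interval. The large-data theories of \cite{DL,AV}
produce renormalised solutions instead.
\item Our solutions are not shown to have finite entropy dissipation
functional, and we do not claim that they are H-solutions or renormalised
solutions. Nothing here shows that a \emph{classical} solution blows up.
\item For $-2\le\gamma\le0$, Theorem~\ref{thm:flex} is false for both
operators. Indeed $|\cK\varphi|\lesssim\jp v^2\jp{v_*}^2$ in that range,
so the set of weak solutions is closed in $\cX_p$.
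\end{enumerate}
\end{remarks}

\subsection{Non-uniqueness in fluid and kinetic equations}

We use convex integration, which goes back to Nash \cite{Nash} and was
brought to fluid mechanics by De Lellis and Sz\'ekelyhidi \cite{DS}. From
that literature we borrow the notion of subsolution, plane building
blocks in the spirit of the Mikado flows of \cite{DaS}, and the use of
concentration to make linear terms negligible, due to Buckmaster and
Vicol \cite{BV} (see also \cite{MS}). Wiedemann \cite{Wie} obtained
existence for arbitrary data in this way for the Euler equations.

The closest kinetic work known to us is that of Gismondi, Golding and
Novack \cite{GGN}, who find a sharp threshold between rigidity and
flexibility for the \emph{isotropic} Landau equation, a model in which
the projection $\Pi$ is absent. For hard spheres, the preprints
\cite{OAI} prove non-uniqueness of renormalised entropy solutions from
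certain data of finite mass, energy and entropy. Here we treat the true
Landau and Boltzmann operators, with smooth data and under the pointwise
bounds \eqref{eq:hydro}.

\subsection{Strategy of proof}

We write the error of an approximate solution as $D^2:S$, where $S$ is a
trace-free matrix field, the \emph{stress}. We then cancel it with the
self-collisions of a non-negative perturbation.

The perturbation is made of thin sheets in $x$. The velocities in one
sheet lie in a flat disc of radius $\delta$ parallel to the sheet, so
that free transport does not disperse it. If the sheets have density
$\rho$ and their total mean density is $m$, they produce a stress of size
$\rho m\delta^{\gamma+2}$. When $\gamma<-2$, this can be of order one
while $\rho$ and $m$ both tend to zero. This is how the hydrodynamic
bounds survive.

The stress so produced oscillates in $x$. Free transport averages it out,
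except at velocities that travel with the sheet. For the Landau operator
this exception is serious, because the \emph{whole} stress sits at such
velocities, and its normal component cannot be moved away. The key
observation (Lemma~\ref{l:flat}) is that for an elongated disc the part
left behind is only about half of the useful part. The error therefore
decreases geometrically.

Finally, we give the sheets independent random phases. A concentration
inequality then controls both the density and the entropy production at
\emph{every} point $(t,x)$.

\subsection{Open questions}

\begin{itemize}
\item For the Boltzmann equation, the range $-2\le\gamma<-2s$ is not
covered. By the last remark above, a counterexample there cannot come
from a statement like Theorem~\ref{thm:flex}.
\item We do not know whether \eqref{eq:hydro} prevents the blow-up of
classical solutions for the physical very soft kernels.
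\item Our exponent $p$ is close to $1$ and is not optimised.
\end{itemize}

\subsection{Organisation of the article}

Section~\ref{s:prelim} puts the collision operators in stress form.
Section~\ref{s:flat} computes the stress of a flat velocity profile.
Theorems~\ref{thm:flex} and~\ref{thm:fail} are proved in
Section~\ref{s:proof}, and Theorem~\ref{thm:rigid} in
Section~\ref{s:rigid}.

\subsection{Notation}

The operators $\nabla$, $D^2$, $\Delta$ act on the velocity variable, and
$D^2:S=\sum\partial_i\partial_jS_{ij}$. All matrices are symmetric, and
$|S|$ is the \emph{sum of the absolute values of the eigenvalues} of $S$.
The \emph{collision invariants} are the linear combinations of
$1,v_1,v_2,v_3,|v|^2$. A function is \emph{rapidly decaying} if its
product with each power of $\jp v=(1+|v|^2)^{1/2}$ is bounded. We set
\[
 \cT^{-1}h(t,x,v)=\int_0^th\big(\tau,x-(t-\tau)v,v\big)\dd\tau .
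\]
In Sections~\ref{s:prelim}--\ref{s:proof}, $Q$ is as in
Theorem~\ref{thm:fail}, and we fix
\begin{equation}\label{eq:kappa}
 \kappa=-\frac{\gamma+2}2\in\Big(0,\frac12\Big],\qquad
 1-\frac1p=\frac\kappa{100}.
\end{equation}

\section{Preliminary results}\label{s:prelim}

\subsection{The collision operator as a double divergence}

\begin{lemma}[Stress of one pair]\label{l:pair}
For $z\ne0$ there is a matrix-valued measure $\Sigma_z$, supported in
$\{|u|\le|z|/2\}$ and of total variation $C|z|^{\gamma+2}$, such that
\[
 \cK\varphi\Big(\bar v+\frac z2,\bar v-\frac z2\Big)
 =\int D^2\varphi(\bar v+u):\dd\Sigma_z(u),\qquad
 \int\dd\Sigma_z=2c_0|z|^{\gamma+2}(\Id-3\hat z\otimes\hat z),
\]
with a constant $c_0>0$. For the Landau operator, $c_0=1$ and
\begin{equation}\label{eq:SigmaL}
 \Sigma_z=|z|^{\gamma+2}\Big[\Pi(z)(\delta_{z/2}+\delta_{-z/2})
 -4\,\hat z\otimes\hat z\int_{-1/2}^{1/2}\delta_{\tau z}\dd\tau\Big].
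\end{equation}
For the Boltzmann operator, there is $q\in(1,\frac32)$ such that
$z\mapsto\Sigma_z$ is continuous with values in $L^q$, and
$\|\Sigma_z\|_{L^q}=C|z|^{\gamma+2-3(1-1/q)}$.
\end{lemma}

\begin{proof}
Formula \eqref{eq:SigmaL} is read off from the definition of $\cK$.

For the Boltzmann operator, take first $\bar v=0$ and a fixed unit vector
$z=e$. The quantity $\varphi'+\varphi'_*-\varphi-\varphi_*$ is even in
$\sigma$. For $\theta\le\pi/2$, the increment $v'-v=v_*-v'_*$ is
$O(\theta)$ and its azimuthal average is $O(\theta^2)$. Hence the
azimuthal average of this quantity is at most
$C(\sin\theta)^{1+\beta}\|\varphi\|_{C^{1,\beta}(B_{1/2})}$. It vanishes
when $\varphi$ is affine. By \eqref{eq:b} and the Morrey and Poincar\'e
inequalities,
\[
 |\cK\varphi|\le C\|D^2\varphi\|_{L^{q'}(B_{1/2})},\qquad
 q'=\frac3{1-\beta}.
\]
The Hahn--Banach theorem gives a representing field
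$\Sigma_e\in L^q(B_{1/2})$. We average it over the rotations that fix
$e$, and then define
\[
 \Sigma_z(u)=|z|^{\gamma-1}\,O\,\Sigma_e(O^Tu/|z|)\,O^T
\]
for any rotation $O$ with $Oe=\hat z$. Continuity in $z$ follows from
that of rotations and dilations in $L^q$. The mean is found by testing
with quadratic forms. The azimuthal average of
$\sigma\otimes\sigma-e\otimes e$ is
$\frac12\sin^2\theta\,(\Id-3e\otimes e)$, which gives
$2c_0=\frac18\int b\sin^2\theta\dd\sigma$.
\end{proof}

Define the bilinear operator
\[
 \bQ[f,g]=\frac12\int\Big(f\big(\cdot+\tfrac z2\big)\,
 g\big(\cdot-\tfrac z2\big)\Big)*\Sigma_z\dd z,
 \qquad\text{so that}\quad Q(f,f)=D^2:\bQ[f,f].
\]
We call a matrix field $S$ \emph{balanced} if $\int\tr S\dd v=0$. By
Lemma~\ref{l:pair}, $\bQ[f,g]$ is balanced. Moreover,
\begin{align}
 \|\bQ[f,g]\|_{L^1}&\le C\,I(f,g),\label{eq:Q1}\\
 \|\bQ[f,g]\|_{L^p_4}+\|\bQ[g,f]\|_{L^p_4}
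 &\le C\|f\|_{L^\infty_8}\|g\|_{L^p_8}.\label{eq:Qp}
\end{align}
To see \eqref{eq:Qp}, let $v,v_*=\bar v\pm z/2$ and $|u|\le|z|/2$. Then
$\jp{\bar v+u}^4\le C\jp z^{-4}\jp v^8\jp{v_*}^8$. Apply Young's
inequality for each $z$, and use
$\int|z|^{\gamma+2}\jp z^{-4}\dd z<\infty$.

\subsection{Trace-free stresses}

\begin{lemma}[Removal of the trace]\label{l:trace}
Let $1<q<\frac32$.
\begin{enumerate}
\item If $S\in L^q_4$ is balanced, there is a trace-free field $S^\circ$
with $D^2:S^\circ=D^2:S$ and $\|S^\circ\|_{L^1}\le C_q\|S\|_{L^q_4}$.
\item If $h\in L^q_6$ is orthogonal to the collision invariants, then
$h=D^2:S$ for a balanced $S$ with $\|S\|_{L^q_4}\le C_q\|h\|_{L^q_6}$.
\end{enumerate}
Both constructions are linear.
\end{lemma}

\begin{proof}
(1) Let $\pi=\tr S$ and
$S^\circ=S+\frac12(D^2\Delta^{-1}\pi-\pi\Id)$. This field is trace-free
and has the same double divergence as $S$. It remains to bound
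$D^2\Delta^{-1}\pi$ in $L^1$.

If $\pi$ has mean zero and is supported in $B_R$, then
$\|D^2\Delta^{-1}\pi\|_{L^1}\le CR^{3(1-1/q)}\|\pi\|_{L^q}$. This follows
from the Calder\'on--Zygmund inequality in $B_{2R}$ and the bound
$CR|v|^{-4}\|\pi\|_{L^1}$ outside. In general, write
$\pi=\sum_k(\pi\one_{A_k}-\varrho\int_{A_k}\pi)$, where $A_0=B_1$, the
other $A_k$ are dyadic shells, and $\varrho$ is a smooth probability
density in $B_1$. The $k$-th term contributes at most
$C2^{6k(1-1/q)-4k}\|\pi\|_{L^q_4}$, which is summable.

(2) Taylor's formula at the origin gives $h=D^2:S$ with
\[
 S(u)=\int_0^1(1-\tau)\,\tau^{-5}\,u\otimes u\;h(u/\tau)\dd\tau .
\]
We have $\int\tr S=\frac12\int|v|^2h=0$. The estimate follows from
Minkowski's inequality, because $\int_0^1\tau^{-3(1-1/q)}\dd\tau<\infty$.
\end{proof}

\section{Technical estimates on flat profiles}\label{s:flat}

Fix an orthonormal frame $(e_1,e_2,e_3)$, with coordinates
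$u=(u',u_3)$, and let
\[
 \Theta=e_2\otimes e_2-e_1\otimes e_1,\qquad
 \Theta'=e_3\otimes e_3-e_2\otimes e_2,\qquad |\Theta|=|\Theta'|=2 .
\]
Fix an even probability density $\phi\in C_c^\infty(-\frac12,\frac12)$
and write $\phi_\ell=\ell^{-1}\phi(\cdot/\ell)$. Our profile is
\[
 \psi^r(u)=c_1\,\phi(u_1)\,\phi_\ell(u_2)\,\phi_r(u_3),\qquad 0<r<1 .
\]

\begin{lemma}[Stress of a flat profile]\label{l:flat}
There are $c_1,I_0>0$ and $\ell\in(0,1)$, independent of the frame, such
that for all small $r$ we have $I(\psi^r,\psi^r)\le I_0$ and
\[
 Q(\psi^r,\psi^r)=D^2:(Y^r+Z^r),
\]
where:
\begin{enumerate}
\item $Y^r$ is smooth, bounded in $C^2$ uniformly in $r$, supported in a
fixed compact subset of $B_2\setminus\{u_3=0\}$, and $\int Y^r=\Theta$;
\item $Z^r$ is trace-free and $\|Z^r\|_{L^1}\le\frac34|\Theta|$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Choice of the constants.} Let $\psi^0$ be the measure on the plane
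$\{u_3=0\}$ obtained at $r=0$. We have
$|z|^{\gamma+2}\le|z'|^{\gamma+2}$, and the right side is locally
integrable on the plane. After the substitutions $v_3=ry$ and
$v_{*3}=ry_*$, dominated convergence therefore allows us to let $r\to0$
in the integrals below. Put
\[
 I_0=\iint|z|^{\gamma+2}\dd\psi^0\dd\psi^0,\qquad
 \mu=\frac1{I_0}\iint\hat z_2^2\,|z|^{\gamma+2}\dd\psi^0\dd\psi^0 .
\]
Then $I(\psi^r,\psi^r)\le I_0$. The number $\mu$ does not depend on
$c_1$. For $c_1=1$,
\[
 \mu I_0\le\frac C\ell\int_{|z_2|\le\ell}z_2^2\,|z'|^\gamma\dd z'
 \le C\ell^{\gamma+3}.
\]
As $\ell\to0$, $I_0$ stays away from zero, and it tends to infinity if
$\gamma=-3$. Hence $\mu\to0$. Fix $\ell$ with $\mu\le\frac16$, and then
$c_1$ such that $\nu:=c_0I_0$ satisfies $\nu(2-3\mu)=1$. Thus
$\nu\le\frac23$. Writing $\bQ^r=\bQ[\psi^r,\psi^r]$ and using that $\phi$
is even, we get
\begin{equation}\label{eq:mean}
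 \lim_{r\to0}\int\bQ^r=\nu\operatorname{diag}(-2+3\mu,\;1-3\mu,\;1)
 =\Theta+\nu\Theta'.
\end{equation}
Below, $\eta>0$ is a small number, and $\varrho$ is a fixed smooth
probability density with compact support in $B_1\setminus\{u_3=0\}$.

\medskip
\emph{The Boltzmann case.} Take $q$ from Lemma~\ref{l:pair}. Since
$\gamma+2-3(1-1/q)>-2$, dominated convergence shows that $\bQ^r$
converges in $L^q$ to a field $\bQ^0$ supported in $B_2$. By
\eqref{eq:mean}, we can choose
$Y\in C_c^\infty(B_2\setminus\{u_3=0\})$ with
\[
 \int Y=\Theta,\qquad\|\bQ^0-\nu\varrho\Theta'-Y\|_{L^q}\le\eta .
\]
Take $Y^r=Y$ and
$Z^r=\nu\varrho\Theta'+(\bQ^r-\nu\varrho\Theta'-Y)^\circ$. By
Lemma~\ref{l:trace}, $\|Z^r\|_{L^1}\le\nu|\Theta|+C\eta$ for small $r$.

\medskip
\emph{The Landau case.} By \eqref{eq:SigmaL}, $\bQ^r$ is supported in the
convex hull of $\supp\psi^r$, which lies in $\{|u_3|\le r\}$. For
$i=1,2$,
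\begin{align*}
 \|\bQ^r_{33}\|_{L^1}
 &\le\iint\psi^r\psi^r_*\,|z|^{\gamma+2}(1+\hat z_3^2)\longrightarrow\nu,\\
 \|\bQ^r_{i3}\|_{L^1}
 &\le C\iint\psi^r\psi^r_*\,|z|^{\gamma+2}|\hat z_3|\longrightarrow0 .
\end{align*}
Decompose
\[
 \bQ^r=\bQ^r_{33}\,\Theta'+O^r+P^r .
\]
Here $O^r$ consists of the entries $(i,3)$ and $(3,i)$ with $i\le2$, so
that $P^r$ only has entries $(i,j)$ with $i,j\le2$. The first two terms
are trace-free. The third is balanced, and $\int P^r\to\Theta$ by
\eqref{eq:mean}.

The operator $\bQ$ commutes with translations. By Leibniz's rule and
\eqref{eq:Q1}, each derivative of $P^r$ in $u'$ is bounded in $L^1$,
uniformly in $r$. We now move $P^r$ off the plane. For $r<\eta$, set
\[
 \tilde Y(u)=\phi_\eta(u_3-\eta)\int_\R P^r(u',y)\dd y,\qquad
 W(u)=\int_{-\infty}^{u_3}(P^r-\tilde Y)(u',y)\dd y .
\]
By the Sobolev embedding in the plane, $\tilde Y$ is smooth and bounded
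in $C^2$ uniformly in $r$. It is supported in
$\{\eta/2\le u_3\le2\eta\}$. The field $W$ is supported in
$\{|u_3|\le2\eta\}$, so $\|\partial_iW\|_{L^1}\le C\eta$ for $i=1,2$,
with $C$ independent of $\eta$ and $r$. Furthermore,
\[
 D^2:(P^r-\tilde Y)=\sum_{i,j\le2}\partial_j\partial_3(\partial_iW_{ij})
 =D^2:\tilde O,
\]
where $\tilde O$ is the trace-free field whose only entries are
$\tilde O_{j3}=\tilde O_{3j}=\frac12\sum_i\partial_iW_{ij}$. The constant
matrix $L^r=\int P^r-\Theta$ is trace-free and tends to zero. Take
\[
 Y^r=\tilde Y-\varrho L^r,\qquad
 Z^r=\bQ^r_{33}\Theta'+O^r+\tilde O+\varrho L^r .
\]
Again $\|Z^r\|_{L^1}\le\nu|\Theta|+C\eta$ for small $r$.

\medskip
In both cases, since $\nu\le\frac23$, it suffices to fix $\eta$ small.
\end{proof}

\section{Convex integration and construction of the solutions}
\label{s:proof}

\subsection{The strategy}

Fix $\bar f$ as in Theorem~\ref{thm:flex}. In this section, $\|\cdot\|_1$
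is the norm of $L^1(\Omega\times\R^3)$. A \emph{subsolution} is a pair
$(f,S)$ with the following properties. The function $f$ is smooth and
positive, and $f-\bar f$ has compact support in $v$ and vanishes near
$t=0$. The field $S\in L^1(\Omega\times\R^3)$ is trace-free, and
\[
 \cT f=Q(f,f)+D^2:S
\]
in the sense of distributions. By \eqref{eq:Qp} and Lemma~\ref{l:trace},
$\bar f$ is the first component of a subsolution.

An \emph{elementary stress} is a field
\[
 S_0=a(t,x)^2\,\one_\cC(v)\,\Theta .
\]
Here $a\ge0$ is smooth and vanishes near $t=0$, $\cC$ is a closed cube,
and $\Theta$ is associated with a frame whose third vector is parallel to
some $k\in\Z^3\setminus\{0\}$. We remove such stresses one at a time.

\begin{prop}[One step]\label{p:step}
Let $(f,S)$ be a subsolution, $S_0$ an elementary stress and
$\eps\in(0,\frac12)$. There is a subsolution $(f+w,\,S-S_0+S_1)$ such
that:
\begin{enumerate}
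\item[(i)] $\|S_1\|_1\le\frac34\|S_0\|_1+\eps$;
\item[(ii)] $w\ge-\eps f$ and $\sup_\Omega\|e^{|v|^2}w\|_{L^p_v}\le\eps$;
\item[(iii)] $\cI(w)\le I_0\|S_0\|_1+\eps$;
\item[(iv)] $\|\Xi[f+w]-\Xi[f]\|_{C(\Omega)}\le\eps$;
\item[(v)] $\|(f+w)(t)\|_{L^2(U_x\times U_v)}\ge1/\eps$ whenever
$U_x\subset\T^3$ and $U_v\subset\cC$ are balls of radius $\eps$ and
$a(t,\cdot)\ge\eps$ on $U_x$.
\end{enumerate}
\end{prop}

The proof occupies the next three subsections. The perturbation depends
on a parameter $\delta\to0$. Constants implied by $\lesssim$ may depend
on $f$, $S_0$, $T$ and $Q$, but not on $\delta$.

\subsection{The perturbation}

\subsubsection{The sheets}
Let $v_1,\dots,v_J$ be the points of $\delta^2\Z^3\cap\cC$, so that
$\delta^6J\to|\cC|$. Put
\[
 \Lambda=\delta^{-6+\kappa},\qquad\lambda=\lceil\delta^{-12}\rceil,
 \qquad r=\delta^{18}.
\]
Define $\psi_j(v)=\delta^{-3}\psi^r((v-v_j)/\delta)$, and define $Y_j$
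and $Z_j$ from $Y^r$ and $Z^r$ by the same rescaling. By
Lemma~\ref{l:flat} and \eqref{eq:kappa},
\begin{equation}\label{eq:scaled}
 Q(\psi_j,\psi_j)=\delta^{-2\kappa}D^2:(Y_j+Z_j),\qquad
 I(\psi_j,\psi_j)\le\delta^{-2\kappa}I_0 .
\end{equation}
Also $\|\psi_j\|_{L^1}=c_1$ and $\|\psi_j\|_\infty\lesssim\delta^{-21}$.

Fix a non-negative $G_0\in C_c^\infty(-1,1)$ with $\int G_0^2=1$. Let $G$
be the $1$-periodic function equal to $\Lambda^{1/2}G_0(\Lambda y)$ for
$|y|\le\frac12$. Then $G^2-1$ has a periodic primitive bounded by $1$,
and $\int_0^1G\lesssim\Lambda^{-1/2}$. For phases $\vartheta_j\in\R/\Z$
to be chosen, set
\[
 y_j=\lambda k\cdot(x-tv_j)+\vartheta_j,\qquad G_j=G(y_j),\qquad
 g=\delta^{3+\kappa}\,a\sum_jG_j\psi_j .
\]
Let $\one_j(t,x)$ be the indicator of the sheet
$\{\operatorname{dist}(y_j,\Z)\le1/\Lambda\}$. An integration by parts in
the direction $k$ gives, uniformly in $j$ and in the phases,
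\begin{equation}\label{eq:equi}
 \int_\Omega a^2G_j^2=\int_\Omega a^2+O(1/\lambda).
\end{equation}
We shall also need the functions
\[
 d_j(t,x)=a^2\int Y_j:D^2\ln f\dd v ,
\]
which are bounded in $C^1(\Omega)$ uniformly in $j$ and $\delta$.

\begin{lemma}[Choice of the phases]\label{l:phases}
For small $\delta$, the phases can be chosen so that
\begin{gather}
 \sup_\Omega\sum_j\one_j\lesssim\delta^{-\kappa},\qquad
 \sup_\Omega\Big|\delta^6\sum_jd_j\,(G_j^2-1)\Big|
 \lesssim\delta^{\kappa/4},\label{eq:lln}\\
 \delta^{6+2\kappa}\sum_{i\ne j}I(\psi_i,\psi_j)\int_\Omega G_iG_j
 \lesssim\delta^\kappa .\label{eq:cross}
\end{gather}
\end{lemma}

\begin{proof}
Take the phases independent and uniformly distributed.

A cylinder of radius $\delta$ with axis parallel to $e_3$ contains
$O(\delta^{-4})$ of the points $v_j$. Hence the marginal of
$\sum_j\psi_j$ on the plane $e_3^\perp$ is $O(\delta^{-6})$, and it has
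bounded support. Using $|z|^{\gamma+2}\le|z'|^{\gamma+2}$, we get
$\sum_{i,j}I(\psi_i,\psi_j)\lesssim\delta^{-12}$. For $i\ne j$ we have
$\mathbb E[G_iG_j]\lesssim1/\Lambda$. The left side of \eqref{eq:cross}
thus has expectation $O(\delta^\kappa)$. By Markov's inequality,
\eqref{eq:cross} holds with probability at least $\frac12$.

Next fix $(t,x)$, and let $\one'_j$ be defined like $\one_j$, with
$2/\Lambda$ in place of $1/\Lambda$. Each of the two families
\[
 \delta^6d_j(G_j^2-1),\qquad\delta^6(\Lambda\one'_j-4)
 \qquad(1\le j\le J)
\]
consists of independent centred variables. They are bounded by
$C\delta^6\Lambda=C\delta^\kappa$, and the sum of their variances is at
most $C\delta^{12}J\Lambda\lesssim\delta^\kappa$. By Bernstein's
inequality, the sum of each family is at most $\delta^{\kappa/4}$ in
absolute value, except with probability $2\exp(-c\delta^{-\kappa/2})$.

With probability tending to one, these bounds hold simultaneously on a
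$\delta^{30}$-net of $\Omega$ with $O(\delta^{-120})$ points. The first
sum has Lipschitz constant $O(\lambda\Lambda^2)=O(\delta^{-24})$. Between
a point and the nearest point of the net, each $y_j$ changes by
$O(\delta^{18})\ll1/\Lambda$, so $\one_j$ at the former is at most
$\one'_j$ at the latter. This proves \eqref{eq:lln}.
\end{proof}

We fix such phases. On $\supp\psi_j$ we have
$|k\cdot(v-v_j)|\lesssim\delta r$, and $\lambda\Lambda r\lesssim1$. Since
$\cT G_j=\lambda k\cdot(v-v_j)\,G'(y_j)$, it follows that
\[
 g+|\cT g|\lesssim\delta^{3\kappa/2}\sum_j\one_j\psi_j .
\]
Together with \eqref{eq:lln} and
$\|\psi_j\|_{L^p}\lesssim\delta^{-21\kappa/100}$, this gives, at
\emph{every} point of $\Omega$,
\begin{equation}\label{eq:g}
 \big\|g+|\cT g|\big\|_{L^1_v}\lesssim\delta^{\kappa/2},\qquad
 \big\|g+|\cT g|\big\|_{L^p_v}\lesssim\delta^{\kappa/4},\qquad
 \|g\|_{L^\infty_v}\lesssim\delta^{-21}.
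\end{equation}

\subsubsection{The correctors}
The first corrector absorbs the oscillating part of $Q(g,g)$. Let
\[
 \omega=\delta^6a^2\sum_j(G_j^2-1)\,D^2:Y_j,\qquad h_1=\cT^{-1}\omega .
\]
We have $|D^2:Y_j|\lesssim\delta^{-5}$. For $v\in\supp Y_j$,
Lemma~\ref{l:flat}(1) gives $|k\cdot(v-v_j)|\gtrsim\delta$. Along a line
of free transport with such a velocity, the phase $y_j$ therefore moves
at constant speed $\gtrsim\lambda\delta$. Integrating by parts, the
integral of $a^2(G_j^2-1)$ along the line is $O(1/(\lambda\delta))$.
Using also \eqref{eq:lln}, we obtain
\begin{equation}\label{eq:h1}
 \|\omega\|_\infty\lesssim\delta^{-5},\qquad
 \|h_1\|_\infty\lesssim\delta^{-6}\lambda^{-1}\le\delta^6 .
\end{equation}
Both functions are supported within distance $2\delta$ of $\cC$.

The second corrector restores the conservation laws. Fix a non-zero
$\chi\in C^\infty_c(\R^3)$, with $\chi\ge0$, supported at distance at
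least $1$ from $\cC$. For a function $h$ of $v$, let $\cP h$ be the
product of $\chi$ with the unique collision invariant for which $h-\cP h$
is orthogonal to all collision invariants. Put
\[
 h_2=-\cT^{-1}\cP\cT g,\qquad h=h_1+h_2,\qquad w=g+h .
\]
By \eqref{eq:g} and \eqref{eq:h1},
$\|h\|_\infty\lesssim\delta^{\kappa/2}$. By construction,
\begin{equation}\label{eq:Tw}
 \cT w=\omega+(1-\cP)\cT g .
\end{equation}

The function $w$ is smooth and vanishes near $t=0$. Its support in $v$
lies in a ball $B$ independent of $\delta$, and $f$ is bounded below on
$\Omega\times B$. Since $g\ge0$, (ii) follows for small $\delta$. We also
have $f+w\ge g+f/2$.

For (v), note that $\int_{U_x}G_j^2\dd x=|U_x|+O(1/\lambda)$, as one sees
by integrating along lines parallel to $k$. At least $c_\eps\delta^{-6}$
of the $\psi_j$ are supported in $U_v$, and
$\int\psi_j^2\gtrsim\delta^{-21}$. Hence
$\int_{U_x\times U_v}g^2\ge c_\eps\delta^{2\kappa-21}$, which tends to
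infinity. This proves (v).

\subsection{The new stress}

By \eqref{eq:scaled},
\[
 Q(g,g)=\omega+D^2:\big(a^2\bar Y+Z+X\big),
\]
where
\[
 \bar Y=\delta^6\sum_jY_j,\qquad Z=\delta^6a^2\sum_jG_j^2Z_j,\qquad
 X=\delta^{6+2\kappa}a^2\sum_{i\ne j}G_iG_j\,\bQ[\psi_i,\psi_j].
\]
Let $L=\bQ[f,w]+\bQ[w,f]+\bQ[h,w]+\bQ[g,h]$. By \eqref{eq:Tw}, the term
$\omega$ cancels, and
\begin{multline}\label{eq:new}
 \cT(f+w)-Q(f+w,f+w)=D^2:(S-S_0-Z)\\
 +(1-\cP)\cT g-D^2:\big(a^2(\bar Y-\one_\cC\Theta)+X+L\big).
\end{multline}

The field $Z$ is trace-free. By Lemma~\ref{l:flat}(2) and
\eqref{eq:equi},
\[
 \limsup_{\delta\to0}\|Z\|_1\le\frac34|\Theta|\,|\cC|\int_\Omega a^2
 =\frac34\|S_0\|_1 .
\]
We now check that each term in the second line of \eqref{eq:new} is
small.
\begin{itemize}
\item The function $(1-\cP)\cT g$ is orthogonal to the collision
invariants. By \eqref{eq:g}, it is $O(\delta^{\kappa/4})$ in
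$L^\infty_{t,x}L^p_6$.
\item The field $\bar Y-\one_\cC\Theta$ is balanced. The expression
$\bar Y(v)=\delta^3\sum_jY^r((v-v_j)/\delta)$ is a Riemann sum of mesh
$\delta$. It is bounded, and it equals $\one_\cC\Theta+O(\delta)$ at
distance more than $2\delta$ from $\partial\cC$. Its support is bounded.
So $\bar Y-\one_\cC\Theta\to0$ in $L^p_4$.
\item The field $X$ is balanced and supported in a fixed ball. By
\eqref{eq:Q1} and \eqref{eq:cross}, $\|X\|_1\lesssim\delta^\kappa$. The
definition of $\bQ$ gives
$\|X\|_\infty\lesssim\|g\|_\infty^2\lesssim\delta^{-42}$. By
interpolation and \eqref{eq:kappa},
$\|X\|_{L^p(\Omega\times\R^3)}\lesssim\delta^{\kappa/2}$.
\item The field $L$ is balanced. By \eqref{eq:Qp} and \eqref{eq:g}, it is
$O(\delta^{\kappa/4})$ in $L^\infty_{t,x}L^p_4$.
\end{itemize}
Apply Lemma~\ref{l:trace} at each $(t,x)$. The second line of
\eqref{eq:new} becomes $D^2:S'$, with $S'$ trace-free and
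$\|S'\|_1\to0$. Setting $S_1=S'-Z$ gives the required subsolution and
proves (i).

For (iii), we use \eqref{eq:scaled}, \eqref{eq:equi} and
\eqref{eq:cross} to get
\[
 \limsup_{\delta\to0}\cI(g)\le I_0\,|\cC|\int_\Omega a^2
 \le I_0\|S_0\|_1 .
\]
The other terms in $\cI(w)$ are
$O(\|h\|_\infty\|g+|h|\|_1)$, and they tend to zero.

\subsection{The entropy production}

Since $\int\cT w\dd v=0$, formula \eqref{eq:Tw} gives
\begin{align*}
 \Xi[f+w]-\Xi[f]
 &=\int\cT f\,\ln\Big(1+\frac wf\Big)\dd v
 +\int\big((1-\cP)\cT g\big)\ln(f+w)\dd v\\
 &\quad+\int\omega\ln f\dd v+\int\omega\ln\Big(1+\frac wf\Big)\dd v .
\end{align*}
All the integrals are over $B$, and the right side is smooth on $\Omega$.
On $B$ we have $|\ln(1+w/f)|\lesssim\min(|w|,|\ln\delta|)$ and
$|\ln(f+w)|\lesssim|\ln\delta|$.

By \eqref{eq:g}, the first two integrals are
$O(\delta^{\kappa/2}|\ln\delta|)$. The third equals
$\delta^6\sum_jd_j(G_j^2-1)$, which is $O(\delta^{\kappa/4})$ by
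\eqref{eq:lln}. In the fourth, $h_2$ vanishes on the support of $\omega$.
So $w=h_1$ there, except on $\bigcup_j\supp\psi_j$, a set of measure
$O(J\delta^3r)=O(\delta^{15})$. By \eqref{eq:h1}, the fourth integral is
$O(\delta^{-5}(\delta^6+\delta^{15}|\ln\delta|))$.

All four bounds are uniform on $\Omega$. This proves (iv) and completes
the proof of Proposition~\ref{p:step}.\qed

\subsection{Proof of Theorem~\ref{thm:flex}}

Since each step gains only a fixed factor, we must decompose the stress
without increasing its norm.

\begin{lemma}[Decomposition]\label{l:dec}
Let $S\in L^1(\Omega\times\R^3)$ be trace-free and let $\eta>0$. There
are finitely many elementary stresses $S_0^i$ with
\[
 \Big\|S-\sum_iS_0^i\Big\|_1\le\eta,\qquad
 \sum_i\|S_0^i\|_1\le\|S\|_1+\eta .
\]
\end{lemma}

\begin{proof}
Approximate $S$ by a step function on finitely many disjoint sets of the
form (box)$\,\times\,$(cube). Let $A$ be one of its values. This matrix
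is trace-free, with eigenvalues $\alpha_1\le\alpha_2\le\alpha_3$ and unit
eigenvectors $n_i$. If $\alpha_2\ge0$, then
\[
 A=\sum_{i=2,3}\alpha_i\,(n_i\otimes n_i-n_1\otimes n_1),\qquad
 |A|=2\alpha_2+2\alpha_3 ,
\]
so the norms add up exactly. If $\alpha_2<0$, apply this to $-A$.
Finally, approximate each frame by one whose third vector has a rational
direction, and each non-negative multiple of the indicator of a box by a
function $a^2$.
\end{proof}

\subsubsection{The iteration}
Start from a subsolution $(f^1,S^1)$ with $f^1=\bar f$. Choose $R>0$ such
that $R_n=(9/10)^nR$ satisfies $\|S^1\|_1\le R_1$.

Suppose that $\|S^n\|_1\le R_n$. Apply Lemma~\ref{l:dec} to $S^n$ with
$\eta=R_n/40$. Add to the resulting family one more elementary stress, of
norm at most $R_n/40$, with $\cC=[-n,n]^3$ and with $a>0$ for $t\ge T/n$.
Apply Proposition~\ref{p:step} to the members of the family one after the
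other, with tolerances whose sum is at most $R_n/20$. We obtain a
subsolution $(f^{n+1},S^{n+1})$ with
\[
 \|S^{n+1}\|_1\le\Big(\frac1{20}+\frac34\cdot\frac{21}{20}
 +\frac1{20}\Big)R_n\le R_{n+1}.
\]

List all the successive perturbations as $w_1,w_2,\dots$, with tolerances
$\eps_1,\eps_2,\dots$, and let $F_i=\bar f+\sum_{l\le i}|w_l|$. Each
$\eps_i$ is chosen after $w_1,\dots,w_{i-1}$. We may therefore also
require that
\[
 \eps_i\le2^{-i}\eps,\qquad\int_\Omega I(F_{i-1},w_i)\le2^{-i}.
\]
The second condition follows from (ii) for small $\eps_i$, because
$\int F_{i-1}(v_*)|z|^{\gamma+2}\dd v_*$ is bounded. For the additional
stress of stage $n$, we also take $\eps_i$ smaller than $1/n$ and than
the minimum of $a$ on $\{t\ge T/n\}$.

\subsubsection{The limit}
By (ii), the sequence $f^n$ converges in $\cX_p$ and almost everywhere to
$f=\bar f+\sum_iw_i$. We have $f(0)=\bar f(0)$ and
$\sup_\Omega\|e^{|v|^2}(f-\bar f)\|_{L^p}\le\eps$. Moreover,
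$f\ge(1-\eps)f^*$ for every function $f^*$ met in the construction. This
includes $\bar f$.

By (iii) and $\sum R_n<\infty$, the numbers $\cI(F_i)$ are bounded. Thus
$F=\sup_iF_i$ satisfies $\cI(F)<\infty$, and $f^n\le F$. Each $f^n$
satisfies \eqref{eq:weak} up to an error of at most
$C\|S^n\|_1\|D^2\varphi\|_\infty$. Since
$|\cK\varphi|\lesssim|z|^{\gamma+2}$, dominated convergence shows that
$f$ is a weak solution.

Let $t>0$, and let $U$ be a non-empty open set. For all large $n$, we can
apply (v) to the additional stress of stage $n$, with a product of balls
contained in $U$. This gives $\|f(t)\|_{L^2(U)}\ge(1-\eps)n$. Hence
$f(t)\notin L^2(U)$.

It remains to treat the entropy. For $\xi,\zeta\ge0$ we have
\[
 |\xi\ln\xi-\zeta\ln\zeta|\le C_p\big(|\xi-\zeta|^{1/2}
 +|\xi-\zeta|\,(\xi+\zeta)^{p-1}\big).
\]
By H\"older's inequality, non-negative $f,\tilde f\in L^p_8$ satisfy
\begin{equation}\label{eq:entcont}
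 \int\jp v\,\big|f\ln f-\tilde f\ln\tilde f\big|\dd v
 \le C\|f-\tilde f\|_{L^p_8}^{1/2}
 +C\|f-\tilde f\|_{L^p_8}\|f+\tilde f\|_{L^p}^{p-1}.
\end{equation}
So $\Xi[f^n]\to\Xi[f]$ in the sense of distributions. By (iv),
$\Xi[f^n]-\Xi[\bar f]$ converges uniformly to a continuous function
bounded by $\eps$.\qed

\subsection{Proof of Theorem~\ref{thm:fail}}

Let $F(t,x,v)=f_0(x-tv,v)$, so that $\cT F=0$. Apply
Theorem~\ref{thm:flex} with $\bar f=F$. The resulting solutions belong to
$\cX_p$ and are bounded below by $\bar f/2$, so they satisfy
\eqref{eq:hydro}. They differ from $\bar f$ and converge to it as
$\eps\to0$. There are therefore infinitely many of them.

Suppose now that $F(t,x,\cdot)$ is never a Maxwellian. By compactness of
$\Omega$, there is a ball on which $\ln F(t,x,\cdot)$ is a collision
invariant for no $(t,x)$. Let $\chi\in C_c^\infty(\R^3)$ be non-negative,
and positive on this ball. Let $u(t,x,\cdot)$ be the component of
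$\ln F(t,x,\cdot)$ orthogonal to the collision invariants in
$L^2(\chi\dd v)$. Then $\int\chi u^2\dd v\ge c>0$ on $\Omega$.

For small $\tau>0$, the function $\bar f=F-\tau\cT^{-1}(\chi u)$
satisfies the assumptions of Theorem~\ref{thm:flex}, with
$\bar f(0)=f_0$. Moreover,
\[
 \Xi[\bar f]=-\tau\int\chi u\ln\bar f\dd v
 =-\tau\int\chi u^2\dd v+O(\tau^2)\le-\frac{c\tau}2 .
\]
Apply Theorem~\ref{thm:flex} to this $\bar f$ with $\eps<c\tau/2$, and
conclude as before.\qed

\section{Rigidity for moderately soft potentials}\label{s:rigid}

In this section $Q$ is the Landau operator, $-2\le\gamma\le0$, and $f$ is
as in Theorem~\ref{thm:rigid}. We regard $f$ as a periodic function of
$x\in\R^3$. The matrix
\[
 A(t,x,v)=\int|z|^{\gamma+2}\,\Pi(z)\,f(t,x,v_*)\dd v_*
\]
is continuous because $f\in\cX_p$. It is positive definite because $M>0$.
Fix a point $\zeta_0=(t_0,x_0,v_0)$ with $0<t_0<T$, and let
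$A_0=A(\zeta_0)$. We argue by freezing the coefficients at $\zeta_0$.

\subsection{The Kolmogorov operator}

Let $\Gamma F$ be the solution of $\cT u-A_0:D^2u=F$ on
$(0,T)\times\R^3\times\R^3$ with zero initial value. We use two known
facts.
\begin{enumerate}
\item[(K1)] For $1<q<\infty$, the operators $\partial_i\partial_j\Gamma$,
$\partial_i\Gamma\partial_j$ and $\Gamma\partial_i\partial_j$ are bounded
on $L^q$.
\item[(K2)] The operators $\Gamma$, $\partial_i\Gamma$ and
$\Gamma\partial_i$ are bounded from $L^q$ to $L^{\bar q}$ whenever
$0\le1/q-1/\bar q<1/14$.
\end{enumerate}
The first two bounds in (K1) are the constant coefficient cases of
\cite{DY1} and \cite{DY2}. The third follows from the first by duality,
after reversing $t$ and $x$. Fact (K2) is Young's inequality for the
explicit Gaussian kernel. This kernel and its first velocity derivatives
belong to $L^m((0,T)\times\R^6)$ for $1\le m<14/13$.

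\subsection{Gain of integrability}

\begin{lemma}\label{l:gain}
Let $1<q\le\bar q<\infty$ with $1/q-1/\bar q<1/14$. If $f$ is in $L^q$
near $\zeta_0$, then it is in $L^{\bar q}$ near $\zeta_0$.
\end{lemma}

\begin{proof}
Let $\eta\in(0,1)$ be small. Let $\chi$ be a smooth cutoff, equal to $1$
near $\zeta_0$ and supported in the ball $V$ of centre $\zeta_0$ and
radius $\eta$. Put $g=\chi f$, and use the test function
$\Psi=\chi\varphi$. With $\bar v=(v+v_*)/2$, symmetry in $(v,v_*)$ gives
\begin{multline}\label{eq:split}
 \frac12\iint ff_*\cK\Psi=\int fA:D^2\Psi
 -4\iint_{|z|>\eta}ff_*|z|^\gamma z\cdot\nabla\Psi(v)\\
 -4\iint_{|z|\le\eta}ff_*|z|^\gamma z\cdot
 \big(\nabla\Psi(v)-\nabla\Psi(\bar v)\big).
\end{multline}
The second term is a locally bounded drift. In the third,
\[
 z\cdot\big(\nabla\Psi(v)-\nabla\Psi(\bar v)\big)
 =\chi(v)\int_0^{1/2}z\otimes z:D^2\varphi(v-\tau z)\dd\tau+\mathcal E .
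\]
The remainder $\mathcal E$ vanishes unless $(t,x,v)$ is within distance
$2\eta$ of $\zeta_0$, and
\[
 |\mathcal E|\le C_\eta|z|^2\Big(|\varphi(\bar v)|+|\nabla\varphi(\bar v)|
 +\int_0^{1/2}|\nabla\varphi(v-\tau z)|\dd\tau\Big).
\]

Let $m_\eta=\sup_{t,x,v}\int_{|z|\le\eta}f_*\dd v_*$, which tends to zero
with $\eta$ since $f\in\cX_p$. For $0\le\tau\le\frac12$ and any exponent
$\ell\in(1,\infty)$, we claim that
\begin{equation}\label{eq:schur}
 \iint_{|z|\le\eta}|u(v)|\,f_*\,|z|^{\gamma+2}\,|\phi(v-\tau z)|
 \dd v\dd v_*\le8m_\eta\|u\|_{L^\ell}\|\phi\|_{L^{\ell'}} .
\end{equation}
Indeed $|z|^{\gamma+2}\le1$; this is where $\gamma\ge-2$ is essential.
Apply H\"older's inequality. In the factor that contains $\phi$, change
variable from $v$ to $y=(1-\tau)v+\tau v_*$. Then $\dd v\le8\dd y$ and
$|y-v_*|\le\eta$, which proves the claim.

Collecting the terms of \eqref{eq:split} that contain $D^2\varphi$, we
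obtain
\[
 \cT g-A_0:D^2g=D^2:(\mathcal Ag)+\nabla\cdot F_1+F_0 .
\]
Here $\mathcal A$ is the linear operator defined by duality, for matrix
fields $\Phi$, by
\[
 \int\mathcal Au:\Phi=\int_Vu\,(A-A_0):\Phi
 -4\int_0^{1/2}\!\!\iint_{|z|\le\eta}u(v)f_*\,|z|^\gamma z\otimes z:
 \Phi(v-\tau z)\dd\tau ,
\]
with integration in $(t,x)$ understood. By \eqref{eq:schur}, all the
other terms are bounded by
$C_\eta(\|\varphi\|_{L^{q'}}+\|\nabla\varphi\|_{L^{q'}})$. So we may take
$F_0,F_1\in L^q$.

By \eqref{eq:schur} and the continuity of $A$, the norms of $\mathcal A$
on $L^q$ and on $L^{\bar q}$ tend to zero with $\eta$. Since $g$ has
compact support,
\[
 g=\Gamma D^2:(\mathcal Ag)+\Gamma(\nabla\cdot F_1+F_0).
\]
By (K2), the last term is in $L^q\cap L^{\bar q}$. By (K1), for small
$\eta$ the operator $\Gamma D^2:\mathcal A$ is a contraction on both
spaces. The Neumann series for $g$ therefore converges in $L^{\bar q}$.
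\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}

We start from $f\in L^p_{\rm loc}$ and apply Lemma~\ref{l:gain} finitely
many times at each point. This shows that $f\in L^q_{\rm loc}$ for every
$q<\infty$. Since $|z|^{\gamma+1}$ is locally integrable, the same is
true of $\nabla A$ and of $\mathbf b=\int f_*|z|^\gamma z\dd v_*$. The
equation now reads
\[
 \cT f=D^2:(Af)+4\nabla\cdot(\mathbf bf).
\]

Take cutoffs $\chi$ and $\tilde\chi$ near $\zeta_0$, with $\chi=1$ near
$\zeta_0$ and $\tilde\chi=1$ on $\supp\chi$. Let $g=\chi f$ and
$\tilde A=\tilde\chi(A-A_0)$. Then
\[
 g=\Gamma D^2:(\tilde Ag)+\Gamma(\nabla\cdot F_1+F_0),\qquad
 F_0,F_1\in L^{15}.
\]
Consider the space
$\mathcal Y=\{u\in L^{15}\cap L^\infty:\nabla u\in L^{15}\}$. By (K1) and
(K2), the last term belongs to $\mathcal Y$. For $u\in\mathcal Y$, write
\[
 \Gamma D^2:(\tilde Au)=\Gamma\nabla\cdot
 \big(\tilde A\nabla u+u\,\nabla\cdot\tilde A\big).
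\]
Its norm in $\mathcal Y$ is at most
$C(\|\tilde A\|_\infty+\|\nabla\tilde A\|_{L^{15}})\|u\|_{\mathcal Y}$.

We make $\|\tilde A\|_\infty$ small by shrinking the support of
$\tilde\chi$. We then make $\|\nabla\tilde A\|_{L^{15}}$ small by
shrinking it further in time only. The map
$u\mapsto\Gamma D^2:(\tilde Au)$ is now a contraction on both $L^{15}$
and $\mathcal Y$. Hence $g\in\mathcal Y$, and $f$ is bounded near
$\zeta_0$.\qed

\begin{thebibliography}{99}

\bibitem{AV} R.~Alexandre and C.~Villani, On the Boltzmann equation for
long-range interactions, \emph{Comm. Pure Appl. Math.} 55 (2002).

\bibitem{BCG} J.~Bedrossian, J.~Chen, M.~P.~Gualdani, S.~Ji, V.~Vicol and
J.~Yang, Finite time singularities in the Landau equation with very hard
potentials, arXiv:2602.05981.

\bibitem{BV} T.~Buckmaster and V.~Vicol, Nonuniqueness of weak solutions
to the Navier--Stokes equation, \emph{Ann. of Math.} 189 (2019).

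\bibitem{CSS} S.~Cameron, L.~Silvestre and S.~Snelson, Global a priori
estimates for the inhomogeneous Landau equation with moderately soft
potentials, \emph{Ann. Inst. H. Poincar\'e C} 35 (2018).

\bibitem{DaS} S.~Daneri and L.~Sz\'ekelyhidi Jr., Non-uniqueness and
h-principle for H\"older-continuous weak solutions of the Euler
equations, \emph{Arch. Ration. Mech. Anal.} 224 (2017).

\bibitem{DS} C.~De Lellis and L.~Sz\'ekelyhidi Jr., The Euler equations
as a differential inclusion, \emph{Ann. of Math.} 170 (2009).

\bibitem{Des} L.~Desvillettes, Entropy dissipation estimates for the
Landau equation in the Coulomb case and applications, \emph{J. Funct.
Anal.} 269 (2015).

\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions, On the Cauchy problem for
Boltzmann equations: global existence and weak stability, \emph{Ann. of
Math.} 130 (1989).

\bibitem{DY1} H.~Dong and T.~Yastrzhembskiy, Global $L_p$ estimates for
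kinetic Kolmogorov--Fokker--Planck equations in nondivergence form,
\emph{Arch. Ration. Mech. Anal.} 245 (2022).

\bibitem{DY2} H.~Dong and T.~Yastrzhembskiy, Global $L_p$ estimates for
kinetic Kolmogorov--Fokker--Planck equations in divergence form,
\emph{SIAM J. Math. Anal.} 56 (2024).

\bibitem{GGN} N.~Gismondi, W.~Golding and M.~Novack, A sharp
rigidity/flexibility threshold for the isotropic Landau equation,
arXiv:2608.13758.

\bibitem{GHS} W.~Golding, C.~Henderson and L.~Silvestre, Pointwise bounds
and obstructions to blowup for the Landau and Boltzmann equations,
arXiv:2605.20426.

\bibitem{GIMV} F.~Golse, C.~Imbert, C.~Mouhot and A.~Vasseur, Harnack
inequality for kinetic Fokker--Planck equations with rough coefficients
and application to the Landau equation, \emph{Ann. Sc. Norm. Super. Pisa}
19 (2019).

\bibitem{GS} N.~Guillen and L.~Silvestre, The Landau equation does not
blow up, \emph{Acta Math.} 234 (2025).

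\bibitem{HJ} L.-B.~He and J.~Ji, Regularity estimates for the non-cutoff
soft potential Boltzmann equation with typical rough and slowly decaying
data, arXiv:2305.05856.

\bibitem{HS} C.~Henderson and S.~Snelson, $C^\infty$ smoothing for weak
solutions of the inhomogeneous Landau equation, \emph{Arch. Ration. Mech.
Anal.} 236 (2020).

\bibitem{HST} C.~Henderson, S.~Snelson and A.~Tarfulea, Decay estimates
and continuation for the non-cutoff Boltzmann equation, arXiv:2311.02235.

\bibitem{IMS} C.~Imbert, C.~Mouhot and L.~Silvestre, Decay estimates for
large velocities in the Boltzmann equation without cutoff, \emph{J. \'Ec.
polytech. Math.} 7 (2020); arXiv:1804.06135.

\bibitem{IS} C.~Imbert and L.~Silvestre, Global regularity estimates for
the Boltzmann equation without cut-off, \emph{J. Amer. Math. Soc.} 35
(2022).

\bibitem{ISV} C.~Imbert, L.~Silvestre and C.~Villani, On the monotonicity
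of the Fisher information for the Boltzmann equation, arXiv:2409.01183.

\bibitem{MS} S.~Modena and L.~Sz\'ekelyhidi Jr., Non-uniqueness for the
transport equation with Sobolev vector fields, \emph{Ann. PDE} 4 (2018).

\bibitem{Nash} J.~Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.}
60 (1954).

\bibitem{OAI} OpenAI, Nonuniqueness for the periodic hard-sphere
Boltzmann equation, \emph{and} Nonuniqueness with local conservation for
the hard-sphere Boltzmann equation, preprints (2026),
github.com/openai/math.

\bibitem{OS} Z.~Ouyang and L.~Silvestre, Conditional $L^\infty$ estimates
for the non-cutoff Boltzmann equation in a bounded domain, \emph{Arch.
Ration. Mech. Anal.} 248 (2024).

\bibitem{Sil} L.~Silvestre, A new regularization mechanism for the
Boltzmann equation without cut-off, \emph{Comm. Math. Phys.} 348 (2016).

\bibitem{Vil} C.~Villani, On a new class of weak solutions to the
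spatially homogeneous Boltzmann and Landau equations, \emph{Arch. Ration.
Mech. Anal.} 143 (1998).

\bibitem{Wie} E.~Wiedemann, Existence of weak solutions for the
incompressible Euler equations, \emph{Ann. Inst. H. Poincar\'e C} 28
(2011).

\end{thebibliography}
\end{document}
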